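\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\tC}{\widetilde C}
\newcommand{\tcC}{\widetilde{\mathcal C}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
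\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\id}{\operatorname{id}}

\title[Finite subsets of $M_{g,n}$ lie on complete curves]
{Finite Subsets of $M_{g,n}$ Lie on Irreducible Complete Curves for $g\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $g\geq3$, any finitely many points of $M_g$ lie on an irreducible
complete curve. We prove the same for the complex moduli space $M_{g,n}$,
for every $n$, and for its connected finite \'etale covers. Torsion points
of Prym varieties give a complete family, with prescribed fibres, on which
$n$ points stay distinct. The points are then carried to prescribed
positions by attaching complete curves in configuration spaces, and each
attachment is smoothed on a projective surface.
\end{abstract}

\maketitle
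\tableofcontents

\section{Introduction}

For $g\geq3$ the boundary of $M_g$ in its Satake compactification has
codimension two, so an irreducible complete curve passes through any finite
subset of $M_g$, cf.\ \cite[\S2C]{HM}. Our purpose is to prove the analogous
statement, over $\CC$, for curves with any number of distinct marked points:

\begin{theorem}\label{thm:main}
Let $g\geq3$ and $n\geq1$. Every finite subset of $M_{g,n}$ lies on an
irreducible complete curve. More generally, let $\cM'\to\cM_{g,n}$ be a
connected finite \'etale cover of the moduli stack. Then every finite set of
complex points of $\cM'$ lies in the image of a morphism from a smooth
connected projective curve.
\end{theorem}

Thus any finitely many $n$-pointed curves of genus $g$ occur as fibres of a
single Kodaira fibration with $n$ disjoint sections. The statement for
covers applies, for example, to Hurwitz spaces of branched covers of
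genus-$g$ curves, once these are rigidified by a level structure. The bound
on $g$ is sharp. Since $M_2$ is affine, an irreducible complete curve in
$M_{2,n}$ lies in a fibre over $M_2$. This is the only restriction in genus
two. Writing $F_n(C)\subset C^n$ for the space of ordered $n$-tuples of
distinct points, we have:

\begin{theorem}\label{thm:fixed}
Let $C$ be a smooth projective complex curve of genus at least two. Every
finite subset of $F_n(C)$, or of a connected finite \'etale cover of it, lies
on an irreducible complete curve.
\end{theorem}

The problem of finding complete subvarieties through general points of these
spaces is discussed in \cite[\S2C]{HM} and \cite[\S11]{FL}; a recent account
is in \cite[\S1]{Choi}. For $n=1$ there is no difficulty, because
$M_{g,1}\to M_g$ is proper. Each further forgetful map has affine fibres. In
positive characteristic, Choi \cite{Choi}, extending work of Zaal
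\cite{Zaal}, uses Keel's semiampleness theorem \cite{Keel} to add marked
points one at a time, and obtains a complete surface through every point of
$M_{g,n}$ for $g\geq3$. In characteristic zero both Keel's theorem and
Choi's lifting statement fail, as those papers show.

For arbitrary $n$, two sources of complete curves over $\CC$ were available.
The classical one starts from a curve mapping onto an elliptic curve and
moves $n$ points by translation, cf.\ \cite[Theorem~2.3]{Zaal}. It applies
only to special curves. The second is the recent preprint \cite{Conf}, which
shows that $F_n(C)$ is covered by complete curves for every $C$ of genus at
least two, answering \cite[Question~11.2]{FL}. Every point of $M_{g,n}$
therefore lies on a complete curve along which the underlying curve is
constant \cite[Corollary~4.2]{Conf}. Theorem~\ref{thm:main} lets the
underlying curve vary through prescribed moduli, and both theorems replace
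one prescribed point by an arbitrary finite set.

As in \cite{Conf}, we keep the points apart by placing them in different
fibres of a rational function whose degree stays constant over a complete
base. In Section~\ref{sec:prym} we obtain such functions from divisors $D$ on
an \'etale double cover, with involution $\iota$, for which $D-\iota D$ is
torsion. Divisors of degree $g$ give complete families of functions on a
fixed curve. That case recovers the covering theorem of \cite{Conf}, and we
claim no novelty for it. Divisors of degree $g-1$ degenerate only in
codimension two in moduli. In Section~\ref{sec:family} this allows us to use
the Satake compactification after all, and to construct one complete family
with prescribed unpointed fibres.

The marked points of that family must then be moved. In
Section~\ref{sec:reduction} we attach a complete curve in a fibre and replace
the union by an irreducible curve. This is modelled on the smoothing of
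chains of rational curves \cite{KMM}. Our curves have high genus, however,
and instead of deformation theory we use semiampleness on an auxiliary
surface. The local computation in Section~\ref{sec:calculation} shows that
repeated attachments reach every configuration.

\section{Prym torsion and functions of constant degree}\label{sec:prym}

This section sets up the functions that separate the marked points. We work
over $\CC$. A \emph{family} $\cC\to T$ is a smooth projective morphism whose
fibres are connected curves, and $F_n(\cC/T)$ is the complement of the
diagonals in its $n$-th fibre power $\cC^n_T$. Density refers to the
classical topology.

Let $C$ have genus $g\geq2$, and let $\pi:\tC\to C$ be a connected \'etale
double cover with involution $\iota$. Put
$$
 V=\{\beta\in H^0(\tC,K_{\tC}):\iota^*\beta=-\beta\},
 \qquad
 P=\ker\bigl(\Nm:\Pic^0(\tC)\to\Pic^0(C)\bigr).
$$
Then $P$ is a compact commutative complex Lie group of dimension $g-1$, with
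cotangent space $V$. Its identity component is the Prym variety
\cite{Mumford}. Torsion points are dense in each component of $P$. On the
symmetric powers of $\tC$ define
\begin{equation}\label{eq:us}
 u_s:\tC^{(s)}\longrightarrow P,
 \qquad u_s(D)=\cO(D-\iota D),
 \qquad W_s=u_s\bigl(\tC^{(s)}\bigr).
\end{equation}
We use three elementary properties of these maps.
\begin{enumerate}
\item[(a)] The codifferential of $u_s$ at $D$ is twice the restriction
$V\to H^0(K_{\tC}|_D)$. Hence $u_s$ is submersive at $D$ exactly when no
nonzero form in $V$ vanishes on $D$. This holds for general $D$ if
$s\geq g-1$. In particular $W_{g-1}$ is a component of $P$.
\item[(b)] If $s\leq g-2$, then $W_s$ is closed and nowhere dense in $P$.
\item[(c)] If $D$ and $\iota D$ share a point $p$, then $D=D'+p+\iota p$
with $D'$ effective, and $u_s(D)=u_{s-2}(D')$. So $D$ and $\iota D$ are
disjoint whenever $u_s(D)\notin W_{s-2}$.
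\end{enumerate}

By a \emph{double cover} of a family $\cC\to T$ we mean an \'etale double
cover $\pi:\tcC\to\cC$ with connected fibres over $T$. The groups $P$ then
form a smooth proper group scheme $\cP\to T$, which is locally constant as a
family of real Lie groups. Its $N$-torsion $\cP[N]$ is finite \'etale over
$T$. The sets $W_s$ form a closed subset $\cW_s\subset\cP$.

\begin{lemma}[Functions of constant degree]\label{lem:function}
Let $\tcC\to\cC$ be a double cover of a family over a reduced scheme $T$ of
finite type, and let $\cD\subset\tcC$ be a relative effective divisor of
degree $s\geq1$. Suppose that, for some $N\geq1$, every fibre $D$ of $\cD$ is
disjoint from $\iota D$ and satisfies $Nu_s(D)=0$. Then there are morphisms
$H:\tcC\to\PP^1$ and $f:\cC\to\PP^1$ whose restrictions $H_D$, $f_D$ to a
fibre depend only on $D$ and $N$, and satisfy
\begin{equation}\label{eq:H-f}
 \operatorname{div}H_D=2N(D-\iota D),
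 \qquad H_D\circ\iota=H_D^{-1},
 \qquad f_D\circ\pi=H_D+H_D^{-1}.
\end{equation}
In particular every $f_D$ has degree $2Ns$.
\end{lemma}

\begin{proof}
The line bundle $\cO(N\cD-N\iota\cD)$ is trivial on every fibre. Since $T$ is
reduced, it is trivial locally over $T$. Thus, locally over $T$, there is a
rational function $h$ with divisor $N\cD-N\iota\cD$. Its zeros and poles are
disjoint, so $h$ is a morphism to $\PP^1$. The product $a=h\cdot\iota^*h$ has
trivial divisor, and is therefore a unit pulled back from the base. Put
$H=h^2/a$. Another choice of $h$ differs by a unit from the base, which does
not change $H$. The local morphisms $H$ consequently glue, and their
formation commutes with restriction to fibres. They satisfy
$H\circ\iota=H^{-1}$. The composite of $H$ with $w\mapsto w+w^{-1}$ is then
$\iota$-invariant and descends to $f$.
\end{proof}

Suppose that $f:\cC\to\PP^1$ is nonconstant on each fibre over $T$, and that
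$c_1,\ldots,c_n:T\to\PP^1$ take pairwise distinct values at every point. The
closed subscheme
\begin{equation}\label{eq:Z}
 Z=\{(t,z_1,\ldots,z_n)\in\cC^n_T: f(z_i)=c_i(t)\text{ for all }i\}
\end{equation}
is finite and surjective over $T$, and it is contained in $F_n(\cC/T)$.

\begin{remark}
The divisors $D'$ disjoint from $\iota D'$ with $D'-\iota D'\sim D-\iota D$
correspond to sections of the ruled surface $\PP(\pi_*\cO(D))$ over $C$. The
drop by two in (c) reflects the fixed parity of self-intersections of
sections. For families of minimal sections see \cite{LN}, and for their use
in configuration spaces see \cite{Conf}. We use divisors because they are
convenient when $C$ varies.
\end{remark}

We shall apply the following standard form of Bertini's theorem twice.

\begin{lemma}\label{lem:bertini}
Let $X$ be an irreducible projective variety of dimension at least two, and
let $Y\subset X$ be closed of codimension at least two. Any finite set
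$\Sigma$ of smooth points of $X\setminus Y$ lies on an irreducible complete
curve disjoint from $Y$.
\end{lemma}

\begin{proof}
Blow up $\Sigma$ and intersect $\dim X-1$ general very ample divisors. The
resulting curve is irreducible and misses the inverse image of $Y$. It meets
each exceptional divisor and is contained in none. Take its image in $X$.
\end{proof}

\section{The initial family}\label{sec:family}

Here we prescribe the unpointed fibres and leave the positions of the marked
points free. One function will serve for all values of $n$.

\begin{proposition}\label{prop:initial}
Let $g\geq3$, let $\cN\to\cM_g$ be a connected finite \'etale cover, and let
$\nu_1,\ldots,\nu_k$ be complex points of $\cN$. There are a smooth connected
projective curve $B$ and a morphism $B\to\cN$, with every $\nu_j$ in its
image, such that the induced family $\cC\to B$ admits a morphism to $\PP^1$
which is nonconstant on every fibre. Consequently, for every $n$, the space
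$F_n(\cC/B)$ contains an irreducible complete curve dominating $B$.
\end{proposition}

We begin by choosing a cover of $\cN$. Connected \'etale double covers
$\tC\to C$, together with a level-three structure on $\tC$, have a fine
moduli space which is finite \'etale over $\cM_g$. Let $M$ be a connected
component of its fibre product with $\cN$. It is a smooth quasi-projective
variety of dimension $3g-3$, finite over the coarse space $M_g$ and
surjective onto $\cN$, and its family has a double cover. Choose points
$m_j\in M$ above the $\nu_j$, and paths from $m_1$ to each $m_j$.

By (a), the irreducible closed set $\cW_{g-1}$ has the same dimension as the
smooth scheme $\cP$. It is therefore a connected component of $\cP$, and is
preserved by parallel transport. Transport the sets $W_{g-3}$ from the points
$m_j$ to $m_1$. By (b), their union is closed and nowhere dense. So we may
choose a nonzero torsion point of $W_{g-1}$ at $m_1$ outside this union. Let
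$N$ be its order. Replace $M$ by the connected component of $\cP[N]$
containing this point, and the $m_j$ by its transports along the chosen
paths. We now have a section $\alpha:M\to\cW_{g-1}$, everywhere of order
$N>1$, such that the closed set
\begin{equation}\label{eq:Y}
 Y=\{m\in M:\alpha(m)\in\cW_{g-3}\}
\end{equation}
contains none of the $m_j$.

\begin{lemma}[Codimension of the degeneracy locus]\label{lem:codim}
The set $Y$ has codimension at least two in $M$.
\end{lemma}

\begin{proof}
Let $m\in Y$, with double cover $\tC\to C$. Removing pairs $p+\iota p$ as in
(c), write $\alpha(m)=u_s(D)$, where $s\leq g-3$ and $D$ is disjoint from
$\iota D$. Since $\alpha(m)\neq0$, we have $s\geq1$.

The map $H_D$ has degree $2Ns$, and $\tC$ has genus $2g-1$. By
Riemann--Hurwitz, the total ramification of $H_D$ is $4g-4+4Ns$. Each of the
fibres over $0$ and $\infty$ has at most $s$ points, and so contributes at
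least $2Ns-s$. There are therefore at most $4g-4+2s$ other ramification
points. The involution $\iota$ permutes them freely, so they have at most
$$
 2g-2+s\leq3g-5
$$
images in $C$. The map $w\mapsto w+w^{-1}$ is branched only over $\pm2$, and
$\pi$ is \'etale. By \eqref{eq:H-f}, the map $f_D:C\to\PP^1$ thus has at most
$3g-5$ branch points besides $2$, $-2$ and $\infty$.

Its degree is at most $2N(g-3)$. By the Riemann existence theorem, covers of
bounded degree with such branch loci are parametrized by finitely many
varieties of dimension at most $3g-5$. The image of $Y$ in $M_g$ has at most
this dimension, and $M\to M_g$ is finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
Let $\overline M$ be the normalization of the Satake compactification of
$M_g$ in the function field of $M$. It is projective, and $M$ is the inverse
image of $M_g$. As $g\geq3$, the complement $\overline M\setminus M$ has
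codimension at least two. By Lemmas~\ref{lem:codim} and~\ref{lem:bertini},
there is an irreducible complete curve $B_0\subset M\setminus Y$ through all
the $m_j$.

Over $B_0$, consider the effective divisors $D$ of degree $g-1$ with
$u_{g-1}(D)=\alpha$. They form a closed subset of the relative symmetric
power, which surjects onto $B_0$ because $\alpha$ takes values in
$\cW_{g-1}$. Let $B$ be the normalization of an irreducible complete curve in
this subset which dominates $B_0$. Since $B_0$ misses $Y$, property (c) shows
that the tautological divisor over $B$ is disjoint from its image under
$\iota$. Lemma~\ref{lem:function} gives the required morphism
$f:\cC\to\PP^1$.

For the last assertion, take distinct constants $c_i$ in \eqref{eq:Z}, and
choose an irreducible component of $Z$ which dominates $B$.
\end{proof}

\section{Reduction to moves on a fixed curve}\label{sec:reduction}

We next describe certain displacements of a configuration on a fixed curve.
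We then show that a complete family can be modified to pass through a
displaced configuration, while keeping any finite number of its old points.

Fix $\tC\to C$ as in Section~\ref{sec:prym}. Call $D\in\tC^{(g)}$
\emph{good} if $u_g$ is submersive at $D$ and $\alpha=u_g(D)$ is a torsion
point outside $W_{g-2}$. The reduced fibre
$$
 T_\alpha=u_g^{-1}(\alpha)
$$
is then projective, and smooth of dimension one at $D$. By (c), we can apply
Lemma~\ref{lem:function} over $T_\alpha$, with $N$ the order of $\alpha$.
This gives a morphism $f:T_\alpha\times C\to\PP^1$.

A \emph{motion} is a holomorphic map $t\mapsto(D(t),\bx(t))$ from a disc to
$\tC^{(g)}\times F_n(C)$ such that
\begin{enumerate}
\item[(i)] every $D(t)$ is good, and $u_g(D(t))$ is independent of $t$;
\item[(ii)] the values $f_{D(t)}(x_i(t))$ are pairwise distinct and
independent of $t$;
\item[(iii)] $f_{D(t)}$ is unramified at every $x_i(t)$.
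\end{enumerate}
Let $U\to F_n(C)$ be finite \'etale. Two points of $U$ \emph{differ by a
move} if they lie on one holomorphic lift to $U$ of the map
$t\mapsto\bx(t)$ of a motion.

\begin{lemma}\label{lem:surface}
Let $S$ be a smooth connected projective surface, with a morphism onto a
smooth projective curve $B$ and a section $\sigma$. Let $F$ be a fibre, put
$A=\sigma(B)\cup F$, and let $E\subset S$ be a Zariski closed set disjoint
from $A$. Then every finite subset of $A$ lies on an irreducible complete
curve disjoint from $E$.
\end{lemma}

\begin{proof}
Since $S$ is irreducible and has a section, its fibres over $B$ are
connected. Hence $A$ is connected. Following Goodman \cite{Goodman}, we find
an effective divisor with support $A$ and positive degree on every component
of $A$. Start with $L=\sigma(B)+mF$ for $m\gg0$. Its degree is positive on
$\sigma(B)$ and nonnegative on the other components. If it is zero on some
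component, connectedness gives intersecting components $A_1,A_2$ with
$L\cdot A_1>0$ and $L\cdot A_2=0$. Replace $L$ by $m'L+A_1$ with $m'\gg0$.
All degrees remain nonnegative, the positive ones remain positive, and the
degree on $A_2$ becomes positive. After finitely many steps we have the
desired $L$.

The base locus of $|L|$ lies in $A$, where $\cO(L)$ is ample. The
Zariski--Fujita theorem says that a line bundle on a projective variety which
is ample on its base locus is semiample \cite[Remark~2.1.32]{Lazarsfeld}. A
multiple of $L$ therefore defines a morphism $\phi:S\to S_1$ with connected
fibres onto a normal projective variety. It is birational because $L^2>0$.
An irreducible curve is contracted exactly when $L$ has degree zero on it,
that is, exactly when it is disjoint from $A$. Thus $\phi$ is an isomorphism
over a neighbourhood of $\phi(A)$, and $\phi(E)$ is a finite set disjoint
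from $\phi(A)$. Apply Lemma~\ref{lem:bertini} on $S_1$ and take the strict
transform.
\end{proof}

\begin{proposition}[Smoothing a move]\label{prop:smoothing}
Let $\cC\to B$ be a family of genus $g\geq2$ over a smooth connected
projective curve, and let $\cU\to F_n(\cC/B)$ be finite \'etale. Let
$\Gamma\subset\cU$ be an irreducible complete curve dominating $B$, and let
$\Sigma\subset\Gamma$ be finite. Suppose that $\xi\in\Gamma$ and
$\xi'\in\cU$ lie over the same point $b_0\in B$ and differ by a move in
$\cU_{b_0}$. Then $\Sigma\cup\{\xi'\}$ lies on an irreducible complete curve
in $\cU$ which dominates $B$.
\end{proposition}

\begin{proof}
Write $(D(t),\xi(t))$ for the lifted motion, with $\xi(t_0)=\xi$ and
$\xi(t_1)=\xi'$. We first extend its data over $B$. We are free to replace
$B$ by a smooth connected finite cover and to choose preimages of the given
points, since the resulting curve can be mapped back to $\cU$. Passing to the
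normalization of $\Gamma$, we may assume that $\Gamma$ is the image of a
section $\gamma$ with $\gamma(b_0)=\xi$. Let $\gamma_1,\ldots,\gamma_n$ be
the corresponding disjoint sections of $\cC$. Enlarge $\Sigma$ so that it
meets two different fibres.

The double cover of $\cC_{b_0}$ used in the motion is given by a point of
order two in its Jacobian. After a finite \'etale base change, this point
extends to a section of the relative Jacobian. Represent the section by a
line bundle trivialized along $\gamma_1$. Its square is trivial, so it
defines a double cover $\tcC\to\cC$. After another finite \'etale base
change, the torsion point $u_g(D(t))$ extends to a section $\alpha$ of $\cP$
of the same order. Put
$$
 \cT=\{(b,D)\in\tcC^{(g)}_B:u_g(D)=\alpha(b)\},
$$
with its reduced structure. It is projective over $B$. Since the divisors
$D(t)$ are good, it is smooth over $B$ of relative dimension one at every
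$(b_0,D(t))$. Choose an irreducible complete curve in $\cT$ through
$(b_0,D(t_0))$ which dominates $B$, and pass to its normalization. Smoothness
over the base is preserved, and $\cT$ now has a section $\delta$ with
$\delta(b_0)=D(t_0)$.

Over the Zariski open set where $\alpha(b)\notin\cW_{g-2}$,
Lemma~\ref{lem:function} applies to the tautological divisor over $\cT$, and
gives morphisms
$$
 c_i(b)=f_{\delta(b)}\bigl(\gamma_i(b)\bigr)\in\PP^1.
$$
Let $B^\circ$ be the smaller open set where these values are also pairwise
distinct. It contains $b_0$, by (i) and (ii). Define
\begin{equation}\label{eq:S}
 S^\circ=\bigl\{(b,D,\zeta)\in\cT\times_B\cU:
 b\in B^\circ,\ f_D(z_i)=c_i(b)\text{ for all }i\bigr\},
\end{equation}
where $(z_1,\ldots,z_n)$ is the configuration under $\zeta$. This is a finite
\'etale cover of a scheme of the form \eqref{eq:Z}. It is therefore finite
over $\cT|_{B^\circ}$, and proper over $B^\circ$.

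The scheme $S^\circ$ contains the lifted motion, and also the section
$\sigma=(\delta,\gamma)$ over $B^\circ$. By (iii), the projection
$S^\circ\to\cT$ is \'etale along the motion, so $S^\circ$ is a smooth surface
there. The motion is connected, and hence lies in a single irreducible
component of $S^\circ$ and meets no other. This component contains
$\sigma(B^\circ)$, because $\sigma(b_0)$ lies on the motion.

Let $\overline\cU$ be the normalization of $\cC^n_B$ in $\cU$. It is
projective and contains $\cU$ as an open subset. Take the closure of our
component in $\cT\times_B\overline\cU$, and let $S$ be a projective
resolution of it which is an isomorphism over the smooth locus. The section
$\sigma$ lifts to $S$. Write $\rho:S\to\overline\cU$ for the projection and
put
$$
 E=\rho^{-1}(\overline\cU\setminus\cU).
$$
Taking the closure added no points over $B^\circ$, by properness. So $E$
misses the fibre $S_{b_0}$. It also misses $\sigma(B)$, because
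$\rho\circ\sigma=\gamma$ takes values in $\cU$ on all of $B$.

By Lemma~\ref{lem:surface}, there is an irreducible complete curve in
$S\setminus E$ through the point $(b_0,D(t_1),\xi')$ and through the points
of $\sigma(B)$ above $\Sigma$. Its image under $\rho$ contains
$\Sigma\cup\{\xi'\}$. It meets two different fibres, so it dominates $B$.
\end{proof}

\section{The velocity calculation}\label{sec:calculation}

To finish we need to know that there are enough moves. Throughout this
section $C$ has genus $g\geq2$, and one connected \'etale double cover
$\tC\to C$ is fixed.

\begin{proposition}\label{prop:moves}
Let $U\to F_n(C)$ be a connected finite \'etale cover. Any two points of $U$
are joined by a finite sequence of moves.
\end{proposition}

We compute the velocity of a motion by a formula which does not involve the
torsion order $N$. Let $\mathfrak g(p,x)$ be the Arakelov--Green function of
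$\tC$ \cite[Chapter~II]{Lang}, normalized so that
$\mathfrak g(p,x)-\log|p-x|$ is smooth near the diagonal in a local
coordinate. It is smooth off the diagonal, symmetric, and invariant under
$\iota\times\iota$. Off the diagonal, its Laplacian in $x$ is independent of
$p$. Therefore
$$
 G(p,x)=\mathfrak g(p,x)-\mathfrak g(\iota p,x),
 \qquad x\neq p,\iota p,
$$
is symmetric, harmonic in each variable, and odd under $\iota$ in each
variable. For $D=p_1+\dots+p_g$ put $G_D(x)=\sum_kG(p_k,x)$. If $D$ is good,
then
\begin{equation}\label{eq:logH}
 \log|H_D|=2N\,G_D,
\end{equation}
since the difference extends to a harmonic function on $\tC$ and is odd
under $\iota$. In local coordinates, set
$$
 \lambda(p,x)=2\,\frac{\partial G}{\partial p},
 \qquad
 \mu(p,x)=2\,\frac{\partial G}{\partial x}.
$$
When $p$ and $x$ are close and the same coordinate is used for both,
\begin{equation}\label{eq:poles}
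 \lambda(p,x)=\frac1{p-x}+\text{smooth},
 \qquad
 \mu(p,x)=-\frac1{p-x}+\text{smooth}.
\end{equation}
We also write $\beta(p)$ for the coefficient of a form $\beta\in V$ in a
local coordinate.

Fix $\bx\in F_n(C)$, and lifts $y_j\in\tC$ of its points $x_j$. Let
$$
 \Omega=\bigl(\tC\setminus\pi^{-1}\{x_1,\ldots,x_n\}\bigr)^g.
$$
Let $\Omega'\subset\Omega$ be the open set of tuples $\bp=(p_1,\ldots,p_g)$
of distinct points such that no nonzero form in $V$ vanishes at all of
$p_2,\ldots,p_g$, and such that $\sum_k\mu(p_k,y_j)\neq0$ for every $j$. For
$\bp\in\Omega'$, the linear system
\begin{equation}\label{eq:tangent}
 \dot p_1=1,
 \qquad
 \sum_{k=1}^g\beta(p_k)\dot p_k=0\quad\text{for all }\beta\in V
\end{equation}
has a unique solution. Define $v(\bp)\in T_{\bx}F_n(C)=\CC^n$ by
\begin{equation}\label{eq:velocity}
 v_j(\bp)=-\frac{\sum_k\lambda(p_k,y_j)\,\dot p_k}{\sum_k\mu(p_k,y_j)}.
\end{equation}
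This vector is continuous in $\bp$ in any fixed local coordinates. Changing
the coordinate at $p_1$ only rescales it. Call $\bp\in\Omega'$
\emph{adapted} if $D=\sum_kp_k$ is good and the numbers $|G_D(y_j)|$ are
nonzero and pairwise distinct.

\begin{lemma}[Local flows]\label{lem:flow}
Adapted tuples are dense in $\Omega$. Each of them determines a holomorphic
map $(t,\bz)\mapsto\Phi_t(\bz)\in F_n(C)$, defined for small $t$ and for
$\bz$ near $\bx$, such that $\Phi_0=\id$ and each map $t\mapsto\Phi_t(\bz)$
comes from a motion. The velocity of $\Phi_t(\bx)$ at $t=0$ is $v(\bp)$, and
no coordinate of $\Phi_t(\bx)$ is constant in $t$.
\end{lemma}

\begin{proof}
As functions of $\bp$, the expressions
$$
 G_D(y_j),\qquad G_D(y_j)\pm G_D(y_i)\quad(i\neq j),\qquad
 \sum_k\mu(p_k,y_j)
$$
are sums of harmonic functions of the separate variables $p_k$. They are thus
real analytic on the connected manifold $\Omega$. Each is unbounded as
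$p_1\to y_j$, so its zero set is nowhere dense. It follows that all the
conditions for being adapted, except goodness, hold on a dense open set. On
that set the map $\bp\mapsto u_g(D)$ is a submersion by (a), and hence open.
Torsion points outside $W_{g-2}$ are dense in $P$, which proves the first
assertion.

Let $\bp$ be adapted and put $\alpha=u_g(D)$. By (a), the solution of
\eqref{eq:tangent} spans the tangent line to $T_\alpha$ at $D$. So the
displacement $t$ of $p_1$ is a local coordinate on $T_\alpha$. Write
$D(t)=\sum_kp_k(t)$. The equality $w+w^{-1}=w'+w'^{-1}$ forces
$w'=w^{\pm1}$. Hence \eqref{eq:logH} shows that the values $f_D(x_j)$ are
finite and pairwise distinct. It also shows that $H_D(y_j)\neq\pm1$, and that
$$
 \dd\log H_D=2N\sum_k\mu(p_k,x)\,\dd x
$$
does not vanish at $y_j$. Therefore $f_D$ is unramified at $x_j$. By the
implicit function theorem, the equations
$$
 f_{D(t)}\bigl(\Phi_t(\bz)_j\bigr)=f_D(z_j),\qquad\Phi_0(\bz)=\bz,
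$$
define $\Phi$. Conditions (i)--(iii) hold after shrinking its domain.

Let $y_j(t)$ be the lift of $\Phi_t(\bx)_j$ starting at $y_j$. Then
$H_{D(t)}(y_j(t))$ is constant, and so is $\sum_kG(p_k(t),y_j(t))$. Applying
$\partial/\partial t$ at $t=0$ gives $y_j'(0)=v_j(\bp)$.

Finally, the irreducible component $T$ of $T_\alpha$ through $D$ is a
complete curve. It cannot lie in the affine variety
$(\tC\setminus\{y_j\})^{(g)}$, so some $D'\in T$ contains $y_j$ and has
$f_{D'}(x_j)=\infty$. The morphism $D'\mapsto f_{D'}(x_j)$ is thus
nonconstant on $T$. Consequently $\Phi_t(\bx)_j$ cannot be identically $x_j$.
\end{proof}

Call $\bx$ \emph{regular} if no $y_i$ is a common zero of the forms in $V$
and if, in the case $g=2$, we also have $\mu(y_i,y_j)\neq0$ for all
$i\neq j$. These conditions do not depend on the lifts or on the coordinates.

\begin{lemma}\label{lem:regular}
For every $\bx$ and every flow $\Phi$ as in Lemma~\ref{lem:flow}, the
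configuration $\Phi_t(\bx)$ is regular for a dense set of $t$.
\end{lemma}

\begin{proof}
Fix a nonzero $\beta\in V$. No $y_j(t)$ is constant, so all the
$\beta(y_j(t))$ and $y_j'(t)$ are nonzero outside a discrete set of $t$. This
proves the lemma for $g\geq3$.

Suppose that $g=2$, so that $V=\CC\beta$. By \eqref{eq:poles}, the form
$(\partial\mu/\partial\bar p)\,\dd\bar p\wedge\dd x$ extends smoothly to
$\tC\times\tC$. It is antiholomorphic in $p$ and holomorphic in $x$, because
$G$ is harmonic in each variable. It is also odd under $\iota$ in each
variable. Hence
$$
 \frac{\partial\mu}{\partial\bar p}(p,x)
 =\kappa\,\overline{\beta(p)}\,\beta(x)
$$
for a constant $\kappa$. If $\kappa$ were zero, then for every $x$ the
function $p\mapsto\mu(p,x)$ would be meromorphic with polar divisor
$x+\iota x$. This would make $\iota$ the hyperelliptic involution of the
genus-three curve $\tC$, which is impossible because $\iota$ has no fixed
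points. So $\kappa\neq0$. As $\mu$ is holomorphic in $x$, for $i\neq j$ we
obtain
$$
 \frac{\partial}{\partial\bar t}\,\mu\bigl(y_i(t),y_j(t)\bigr)
 =\kappa\,\overline{\beta(y_i(t))\,y_i'(t)}\;\beta(y_j(t)).
$$
This is nonzero outside a discrete set. The zero set of
$\mu(y_i(t),y_j(t))$ is therefore closed with empty interior.
\end{proof}

\begin{lemma}[The velocities span]\label{lem:span}
If $\bx$ is regular, the vectors $v(\bp)$ with $\bp$ adapted span $\CC^n$.
\end{lemma}

\begin{proof}
Their span $\Lambda$ is closed. By density and continuity, it contains
$v(\bp)$ for every $\bp\in\Omega'$. We show that it contains each standard
basis vector $e_i$.

Fix $i$. Choose distinct points $p_3,\ldots,p_g$ outside
$\pi^{-1}\{x_1,\ldots,x_n\}$ such that no nonzero form in $V$ vanishes at all
of $y_i,p_3,\ldots,p_g$, and such that
\begin{equation}\label{eq:denominator}
 2\mu(y_i,y_j)+\sum_{k\geq3}\mu(p_k,y_j)\neq0
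 \qquad\text{for all }j\neq i.
\end{equation}
For $g=2$ there is nothing to choose, and both conditions follow from
regularity. For $g\geq3$, regularity makes the first a nonempty Zariski open
condition. The second holds on a dense open set, since its left side is real
analytic and is unbounded as $p_3\to y_j$.

In a coordinate centred at $y_i$, take
$$
 p_1=\eps,\qquad p_2=2\eps.
$$
The system \eqref{eq:tangent} remains uniquely solvable at $\eps=0$, where
its solution is $(1,-1,0,\ldots,0)$. Hence
$$
 (\dot p_1,\ldots,\dot p_g)=(1,-1,0,\ldots,0)+O(\eps).
$$
For $j\neq i$, the numerator in \eqref{eq:velocity} tends to
$\lambda(y_i,y_j)-\lambda(y_i,y_j)=0$, and the denominator tends to the
nonzero number \eqref{eq:denominator}. For $j=i$, equation \eqref{eq:poles}
gives
\begin{equation}\label{eq:limit}
 v_i(\bp)
 =-\frac{\eps^{-1}-(2\eps)^{-1}+O(1)}{-\eps^{-1}-(2\eps)^{-1}+O(1)}
 \longrightarrow\frac13.
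\end{equation}
Thus $\bp\in\Omega'$ for small $\eps\neq0$, and $v(\bp)\to e_i/3$. It follows
that $e_i\in\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moves}]
Being joined by a finite sequence of moves is an equivalence relation on the
connected space $U$. It suffices to show that its classes are open. The flows
of Lemma~\ref{lem:flow} lift locally to $U$ and preserve each class.

Suppose first that $\xi\in U$ lies over a regular configuration. By
Lemma~\ref{lem:span}, there are flows $\Phi^1,\ldots,\Phi^n$ whose velocities
at $\xi$ form a basis. The map
$$
 (t_1,\ldots,t_n)\longmapsto
 \Phi^n_{t_n}\circ\dots\circ\Phi^1_{t_1}(\xi)
$$
has invertible differential at the origin. Its image contains a neighbourhood
of $\xi$ and lies in the class of $\xi$.

For arbitrary $\xi$, choose a flow $\Phi$ at $\xi$. By
Lemma~\ref{lem:regular}, there is a small $t$ for which $\Phi_t(\xi)$ lies
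over a regular configuration. The class of $\xi$ then contains a
neighbourhood of $\Phi_t(\xi)$. It also contains the inverse image of that
neighbourhood under $\Phi_t$, which is a neighbourhood of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fixed}]
Let $\cU\to F_n(\cC/B)$ be as in Proposition~\ref{prop:smoothing}. Assume
that its fibres over $B$ are connected, and that it contains an irreducible
complete curve dominating $B$. We claim that every finite subset of $\cU$
lies on such a curve. Suppose that $\Gamma$ is one containing a finite set
$\Sigma$, and let $\xi'$ be another point. The curve $\Gamma$ meets the fibre
of $\xi'$ in some point $\xi$. By Proposition~\ref{prop:moves}, a finite
sequence of moves leads from $\xi$ to $\xi'$. Applying
Proposition~\ref{prop:smoothing} once for each move gives a curve of the same
kind through $\Sigma\cup\{\xi'\}$. The claim follows by induction.

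For Theorem~\ref{thm:fixed}, let $U$ be the given cover of $F_n(C)$, and
enlarge the finite set so that it has at least two points. Take $B=\PP^1$,
$\cC=B\times C$ and $\cU=B\times U$. A constant section is a complete curve
dominating $B$. Apply the claim to any lifts of the given points, and project
to $U$.

For Theorem~\ref{thm:main}, let $\cN\to\cM_g$ be the connected finite \'etale
cover corresponding to the image of $\pi_1(\cM')$ in $\pi_1(\cM_g)$. The
forgetful morphism factors through $\cM'\to\cN$. This map is a topological
fibre bundle which is surjective on fundamental groups, so its fibres are
connected. Apply Proposition~\ref{prop:initial} to the images in $\cN$ of the
given points, and put
$$
 \cU=\cM'\times_{\cN}B.
$$
This is a finite \'etale cover of $F_n(\cC/B)$ with connected fibres over
$B$, and every given point lifts to it. It contains an irreducible complete
curve dominating $B$, namely a component of the inverse image of the curve in
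Proposition~\ref{prop:initial}. By the claim, the lifted points lie on an
irreducible complete curve in $\cU$. Its normalization maps to $\cM'$ and has
all the given points in its image. Taking $\cM'=\cM_{g,n}$, with a finite set
of at least two points, gives the assertion about the coarse space $M_{g,n}$.
\end{proof}

\end{document}
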